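\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\allowdisplaybreaks

\title[Bergman and Cauchy--Szeg\H{o} projections on $C^{1,1}$ domains]{Calder\'on--Zygmund estimates for the Bergman and Cauchy--Szeg\H{o} projections on $C^{1,1}$ domains and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\Sz}{\mathbf{S}}
\newcommand{\Be}{\mathbf{B}}
\newcommand{\Db}{\overline{D}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
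\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $D\subset\CC^n$ be a bounded domain which is strongly pseudoconvex of class $C^2$, or strongly $\CC$-linearly convex of class $C^{1,1}$. We prove that the Bergman and Cauchy--Szeg\H{o} projections of $D$ are Calder\'on--Zygmund operators. As applications, both projections are of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$, and the Cauchy--Szeg\H{o} projection is bounded on $H^1$ and on BMO. Lanzani and Stein obtained the $L^p$ bounds for $C^2$ boundaries, while Stockdale and Wagner obtained the weak type bounds for $C^4$ and $C^3$ boundaries respectively. The proof combines molecules having only weak cancellation with a flow transverse to the complex tangent spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a smooth strongly pseudoconvex domain in $\CC^n$, the Bergman projection and the Cauchy--Szeg\H{o} projection are singular integral operators. This follows from the kernel expansions of Fefferman \cite{F} and of Boutet de Monvel and Sj\"ostrand \cite{BS}, and it leads to their boundedness on $L^p$ for $1<p<\infty$ (see \cite{PS}). For boundaries with few derivatives, the usual substitute is the method of Kerzman and Stein \cite{KS} and Ligocka \cite{Li}. One constructs an explicit non-orthogonal projection $\Cau$ and recovers the orthogonal projection $\Pi$ from the identity
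\[
\Pi(I+\Cau-\Cau^*)=\Cau .
\]

Lanzani and Stein \cite{LS1,LS3} extended this method to strongly pseudoconvex domains of class $C^2$ and proved that both projections are bounded on $L^p$, $1<p<\infty$. They choose $\Cau$ so that $\Cau-\Cau^*$ is the sum of a smoothing operator and an operator of small norm on $L^p$. The choice depends on $p$, so the argument gives neither an endpoint estimate nor a pointwise bound for the kernel. Such results have required more smoothness. Stockdale and Wagner \cite{SW} proved the weak type $(1,1)$ inequality for the Bergman projection on $C^4$ domains and for the Cauchy--Szeg\H{o} projection on $C^3$ domains. Shi \cite{Sh} proved boundary H\"older continuity of the Bergman kernel on $C^{3+\alpha}$ domains.

Lanzani and Stein \cite{LS2} also proved the $L^p$ boundedness of the Cauchy--Leray integral on strongly $\CC$-linearly convex domains of class $C^{1,1}$. However, their treatment of the orthogonal projections does not reach these domains, because the small norm comes from the continuity of the second derivatives of the defining function.

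To our knowledge, two problems have thus remained open: the endpoint bounds on $C^2$ domains, and the full range of $L^p$ bounds on these $C^{1,1}$ domains. This article settles both. Our contributions are as follows.
\begin{enumerate}[{\rm (i)}]
\item We show that both kernels satisfy Calder\'on--Zygmund estimates on a class of $C^{1,1}$ domains containing all the domains of \cite{LS1,LS2,LS3}.
\item We lower the smoothness needed for the weak type $(1,1)$ inequality from $C^4$ and $C^3$ to $C^{1,1}$, and we obtain estimates on $H^1$, BMO and the Bloch space.
\item Unlike \cite{LS1,LS3}, we use no operator of small norm. We use instead that the operators involved commute, up to errors of lower order, with a Lipschitz flow.
\end{enumerate}

\subsection{Main results}

Let $D=\{\rho<0\}$ be a bounded domain in $\CC^n$, $n\ge2$, where $\rho\in C^{1,1}(\CC^n)$ is positive outside $\Db$ and $d\rho\ne0$ on the boundary $bD$. We write $\langle a,b\rangle=\sum_ja_jb_j$, $\partial\rho=(\partial\rho/\partial w_j)_j$ and
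\[
\ell(z,w)=\langle\partial\rho(w),w-z\rangle .
\]

\begin{Definition}\label{def:class}
We say that $D$ has quadratic support functions if there are continuous functions $a_{jk}$ on $bD$ and a constant $c_0>0$ such that
\[
F(z,w):=\ell(z,w)+\sum_{j,k}a_{jk}(w)(w_j-z_j)(w_k-z_k)
\]
satisfies $\re F(z,w)\ge c_0|z-w|^2$ for all $z,w\in bD$ with $|z-w|<c_0$.
\end{Definition}

Every strongly pseudoconvex $C^2$ domain has this property. So does every $C^{1,1}$ domain which is strongly $\CC$-linearly convex, that is,
\begin{equation}\label{clin}
|\ell(z,w)|\ge c|z-w|^2\qquad(z\in\Db,\ w\in bD);
\end{equation}
see Lemma \ref{lem:examples}. An example which is not $C^2$ is given by $\rho(z)=|z|^2+(\re z_1)_+^2-1$. We make no claim when $\rho\in C^{1,1}$ is only assumed to be strictly plurisubharmonic in the sense of distributions.

For $z,w\in\Db$ we put
\[
\delta(z,w)=|z-w|^2+|\ell(z,w)|+|\ell(w,z)|,\qquad d(z,w)=\delta(z,w)+|\rho(z)|+|\rho(w)| .
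\]
We treat two settings at once.
\begin{enumerate}
\item[(B)] $X=D$, $\mu$ is Lebesgue measure, $\nu=n+1$, and $\HH$ is the space of holomorphic functions in $L^2(D)$.
\item[(S)] $X=bD$, $\mu$ is surface measure, $\nu=n$, and $\HH$ is the closure in $L^2(bD)$ of the functions holomorphic in $D$ and continuous on $\Db$.
\end{enumerate}
Let $\Pi$ be the orthogonal projection of $L^2(X,\mu)$ onto $\HH$. It is the Bergman projection $\Be$ in case (B) and the Cauchy--Szeg\H{o} projection $\Sz$ in case (S). Our main theorem reads as follows.

\begin{Theorem}\label{thm:main}
Let $D$ be a bounded $C^{1,1}$ domain with quadratic support functions. In both settings $\Pi$ has a kernel $K$, and there are $\beta,c,C>0$ such that
\begin{equation}\label{size}
|K(z,w)|\le C\,d(z,w)^{-\nu}
\end{equation}
and, whenever $\delta(z,z')\le c\,d(z,w)$,
\begin{equation}\label{holder}
|K(z,w)-K(z',w)|+|K(w,z)-K(w,z')|\le C\Big(\frac{\delta(z,z')}{d(z,w)}\Big)^{\beta}d(z,w)^{-\nu}.
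\end{equation}
\end{Theorem}
\noindent In case (B), $K$ is the Bergman kernel. In case (S) we mean that $\Sz f(z)=\int K(z,w)f(w)\,d\mu(w)$ for $f\in L^2$ and almost every $z\notin\supp f$.

The proof has two steps. In the first we construct an algebra $\MM$ of singular integrals out of molecules. Here we follow an idea of Bui, Li and Ly \cite{BLL}, developed for Hardy spaces of Schr\"odinger operators (see also \cite{Ko} for local Hardy spaces). A molecule of radius $r$ need not have integral zero, since a bound by a power of $r$ serves equally well, and its decay may be checked in the mean over annuli. Both points are needed here. Our holomorphic building blocks have integral $O(r^{1/2})$, and the operators formed from them are at first controlled only in $L^2$.

In the second step we approximate $\Pi$ by an element of $\MM$. This is an inversion problem, and algebras of Calder\'on--Zygmund operators are in general not closed under inversion \cite{Tc}. The flow separates the dyadic scales, so that we can invert one scale at a time. The use of a transverse vector field goes back to \cite{Ba,BoS}, and that of Laplace integrals with a complex phase to \cite{BS}. At a single scale we use polynomial approximation, as is done for band matrices in \cite{DMS}.

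\subsection{Applications}

In the next three theorems $D$ is as in Theorem \ref{thm:main}. Balls, $A_p$ weights, BMO and the atomic space $H^1$ are those of the space of homogeneous type $(X,\delta,\mu)$.

\begin{Theorem}\label{thm:Lp}
Let $\Pi$ be $\Be$ or $\Sz$, and let $1<p<\infty$. Then:
\begin{enumerate}[\upshape(a)]
\item $\Pi$ is of weak type $(1,1)$ and is bounded on $L^p(\mu)$.
\item For $v\in A_p$, the norm of $\Pi$ on $L^p(v\,d\mu)$ is at most $C_p[v]_{A_p}^{\max\{1,1/(p-1)\}}$.
\item If $\omega$ is positive and continuous on $\overline X$, then the orthogonal projection $\Pi_\omega$ of $L^2(\omega\,d\mu)$ onto $\HH$ is bounded on $L^p(\mu)$.
\end{enumerate}
\end{Theorem}
\noindent For $C^2$ domains this recovers the $L^p$ boundedness of the projections considered in \cite{LS1,LS3}.

\medskip
Next we have a $T1$ criterion of the kind obtained in \cite{BLL}; on the circle the logarithmic condition goes back to Stegenga \cite{St}. For a ball $B\subset bD$ of radius $r_B$, let $f_B$ be the mean of $f$ on $B$, and set
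\[
\osc_Bf=\Big(\frac1{\mu(B)}\int_B|f-f_B|^2d\mu\Big)^{1/2},\qquad \|f\|_{BMO}=\|f\|_2+\sup_B\osc_Bf .
\]

\begin{Theorem}\label{thm:T1}
Let $b\in L^\infty(bD)$. The operator $f\mapsto\Sz(bf)$ is bounded on $BMO(bD)$ if and only if
\[
\sup_{r_B\le1}\ \log(2/r_B)\,\osc_B(\Sz b)<\infty .
\]
In particular, $\Sz$ is bounded on $BMO(bD)$ and on $H^1(bD)$.
\end{Theorem}

The last application includes a low regularity form of a theorem of Kerzman \cite{Ke}.

\begin{Theorem}\label{thm:Bloch}
The Bergman kernel extends to a locally H\"older continuous function on $(\Db\times\Db)\setminus\{(z,z):z\in bD\}$. Moreover, $\Be$ maps $L^\infty(D)$ boundedly into the Bloch space:
\[
\dist(z,bD)\,|\nabla\Be f(z)|\le C\|f\|_\infty\qquad(z\in D).
\]
\end{Theorem}

Section 2 contains the geometric facts, the reproducing formula and the flow. Section 3 develops the molecular calculus. Theorem \ref{thm:main} is proved in Section 4, and Theorems \ref{thm:Lp}--\ref{thm:Bloch} in Section 5.

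We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the points and scales involved, and $A\sim B$ if also $B\lesssim A$. The letters $\beta,\gamma,\ep$ denote positive exponents, which may decrease from one occurrence to the next. An integral operator on $(X,\mu)$ and its kernel carry the same name. The operator norm on $L^2(\mu)$ is $\|\cdot\|$, and in an identity between operators $O(\eta)$ denotes an operator of norm $\lesssim\eta$. Finally, $r_j=2^{-j}$.

\section{Preliminaries}

We begin with the standard properties of $\delta$ and $d$.

\begin{Lemma}\label{lem:geom}
\begin{enumerate}[\upshape(i)]
\item Both $\delta$ and $d$ satisfy a quasi-triangle inequality, and $d(z,w)\lesssim d(z',w)+\delta(z,z')$. There is $\kappa>0$ such that $d(z_0,z_m)\lesssim m^\kappa\max_id(z_{i-1},z_i)$ for every chain $z_0,\dots,z_m$.
\item $(X,\delta,\mu)$ is a space of homogeneous type. For $z\in X$,
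\[
\mu\{w:d(z,w)<r\}\lesssim r^\nu\quad(r>0),\qquad \mu\{w:\delta(z,w)<r\}\gtrsim r^\nu\quad(0<r\le1).
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Since $\partial\rho$ is Lipschitz,
\begin{align*}
\rho(w)-\rho(z)&=2\re\ell(z,w)+O(|z-w|^2),\\
\ell(z,w)&=\ell(z,v)+\ell(v,w)+O(|z-v||v-w|).
\end{align*}
These give (i), the last claim by halving the chain repeatedly. They also give $\delta(z,w)\sim|z-w|^2+|\ell(w,z)|$. So a small $\delta$-ball is comparable to the intersection of $X$ with a polydisc about $z$. This polydisc has radius $\min\{r^{1/2},r/|\partial\rho(z)|\}$ in the complex normal direction and $r^{1/2}$ in the other directions. On it $\rho$ is affine up to an error $O(r)$. Hence a fixed proportion of it lies in $D$, and if $z\in bD$ it meets $bD$ in a set of area $\sim r^n$. As $d(z,\cdot)\gtrsim1$ for $z$ away from $bD$, (ii) follows.
\end{proof}

For $\alpha,r>0$ set
\[
G_r^\alpha(z,w)=r^{-\nu}\big(1+d(z,w)/r\big)^{-\nu-\alpha}.
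\]
By Lemma \ref{lem:geom}, $\int G_r^\alpha(z,w)\,d\mu(w)\lesssim1$. By Schur's test, a kernel dominated by $G_r^\alpha$ therefore defines an operator of norm $\lesssim1$. We shall often use
\begin{align}
\int G_r^\alpha(z,v)G_t^\alpha(v,w)\,d\mu(v)&\lesssim G_t^\alpha(z,w)\qquad(r\le t),\label{conv}\\
\min\{\eta r^{-\nu},G_r^\alpha\}&\le\eta^{\alpha/(2\nu+2\alpha)}G_r^{\alpha/2}\qquad(\eta>0).\label{mean}
\end{align}
The first is clear if $d(z,w)\le t$. Otherwise it holds because each $v$ has $d(v,z)\gtrsim d(z,w)$ or $d(v,w)\gtrsim d(z,w)$. The second is a weighted geometric mean.

\begin{Lemma}\label{lem:examples}
If $D$ is strongly pseudoconvex of class $C^2$, or is of class $C^{1,1}$ and satisfies \eqref{clin}, then $D$ has quadratic support functions.
\end{Lemma}
\begin{proof}
The property does not depend on the defining function, since changing $\rho$ multiplies $\ell(z,w)$ by a positive continuous function of $w\in bD$. In the first case take $\rho$ strictly plurisubharmonic near $bD$, put $a_{jk}=-\frac12\partial_j\partial_k\rho$, and apply Taylor's formula.

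In the second case we take $F=\ell-M\ell^2$ with $M$ large. After a translation and a unitary map, $w=0$ and $\ell(z,0)=-iaz_n$ with $a\sim1$. Near $0$ we have $D=\{\im z_n>h(z',x)\}$, where $x=\re z_n$, $h\in C^{1,1}$, $h(0)=0$ and $\nabla h(0)=0$. By \eqref{clin} the points $(z',0)$ are not in $D$, so $h(z',0)\ge0$. Applying \eqref{clin} at $(z',ih(z',0))$ then gives $h(z',0)\ge c|z'|^2$. Hence
\[
h(z',x)\ge c|z'|^2-C|x|(|z'|+|x|)\ge\tfrac c2|z'|^2-C'x^2 .
\]
On $bD$ we have $\re F=ah+Ma^2(x^2-h^2)$, which is $\gtrsim|z|^2$ for $M$ large and $z$ small. All constants are uniform in $w$.
\end{proof}

From now on $D$ has quadratic support functions. By uniform approximation we may take $a_{jk}\in C_c^\infty(\CC^n)$. Let $\chi$ be a smooth cut-off with small support, $0\le\chi\le1$, and $\chi=1$ near $0$. Define $Q=(Q_j)$ and $g_0$ by
\begin{align*}
Q_j(z,w)&=\chi(z-w)\Big(\partial_j\rho(w)+\sum_ka_{jk}(w)(w_k-z_k)\Big)+(1-\chi(z-w))\,\overline{(w_j-z_j)},\\
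g_0(z,w)&=\langle Q(z,w),w-z\rangle-\rho(w).
\end{align*}
The next result adapts the classical construction of peak functions (see \cite{R}).

\begin{Proposition}\label{prop:g}
There is a Lipschitz function $u$ on $\Db\times\Db$ with $|1+ug_0|\sim1$ such that $g=g_0/(1+ug_0)$ has the following properties.
\begin{enumerate}[\upshape(a)]
\item $g$ is Lipschitz on $\Db\times\Db$ and holomorphic in $z\in D$.
\item Both $\re g$ and $\re g_0$ are $\gtrsim|\rho(z)|+|\rho(w)|+|z-w|^2$, and $|g|\sim|g_0|\sim d$.
\item With $h=|z-z'|$ and $h=|w-w'|$ respectively,
\begin{align*}
g(z',w)-g(z,w)&=\ell(z',z)+O\big(h^2+h\,d(z,w)^{1/2}\big),\\
g(z,w')-g(z,w)&=-\ell(w',w)+\rho(w)-\rho(w')+O\big(h^2+h\,d(z,w)^{1/2}\big).
\end{align*}
\end{enumerate}
\end{Proposition}
\begin{proof}
\emph{Step 1: the function $g_0$.} The gradient of $2\re F(z,w)-\rho(w)+\rho(z)$ is $O(|z-w|)$. Suppose $|z-w|\le\eta$ and $\dist(w,bD)\le\eta$. Moving $z$ and $w$ to nearest points of $bD$ changes this function, and also $|z-w|^2$, by $O(\eta(|\rho(z)|+|\rho(w)|))$. Thus for a small fixed $\eta$,
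\begin{equation}\label{Flower}
2\re F(z,w)\ge\rho(w)-\rho(z)+2c_0|z-w|^2-\tfrac12\big(|\rho(z)|+|\rho(w)|\big).
\end{equation}
Choose $\supp\chi\subset\{|\zeta|<\eta\}$ so small that $|F(z,w)|\le\frac12|\rho(w)|$ whenever $w\in D$, $\dist(w,bD)>\eta$ and $z-w\in\supp\chi$. Since $g_0=\chi F+(1-\chi)|z-w|^2-\rho(w)$, we obtain the lower bound for $\re g_0$. Also $g_0=\ell+O(|\rho(w)|+|z-w|^2)$, so $|g_0|\sim d$.

\emph{Step 2: pseudoconvex neighbourhoods.} For $z$ very near $bD$ let
\[
q(z)=\max\{-2\re F(z,w):w\in bD,\ |z-w|\le\eta\}.
\]
Inequality \eqref{Flower} and the choice of a nearest point $w$ give $|q-\rho|\le\frac12|\rho|$. By \eqref{Flower} the maximum is attained where $|z-w|<\eta/4$. So $q$ is locally the maximum of a fixed compact family of pluriharmonic functions. Hence $\max\{q,0\}$, extended by $0$ to $D$, is continuous and plurisubharmonic near $\Db$, and is comparable to $\dist(\cdot,D)$. Its sublevel sets form a basis of pseudoconvex neighbourhoods of $\Db$.

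\emph{Step 3: the correction.} Suppose $\chi(\zeta)=1$ for $|\zeta|<2\eta_1$. Choose a bounded pseudoconvex neighbourhood $\Omega$ of $\Db$ with $\re g_0\gtrsim1$ for $z\in\Omega$, $w\in\Db$, $|z-w|\ge\eta_1$. Consider the form which equals $\bar\partial_z(1/g_0)$ for $|z-w|>\eta_1$ and $0$ for $|z-w|<2\eta_1$. It is smooth and $\bar\partial$-closed on $\Omega$, and it is Lipschitz in $w$ together with all its $z$-derivatives. By H\"ormander's theorem \cite{H}, $\bar\partial$ has a bounded linear solution operator in $L^2(\Omega)$. Let $v(\cdot,w)$ be the resulting solution. Interior elliptic estimates show that $v$ is Lipschitz on $\Db\times\Db$.

Put $u=1+\sup|v|-v$. Then $\re u\ge1$, and $1/g_0+u$ is holomorphic in $z\in D$. Since $\re(1/g_0+u)\ge1$ where $g_0\neq0$, we have $|1+ug_0|\ge\max\{|g_0|,1-C|g_0|\}\gtrsim1$. Moreover
\[
\re g=\frac{\re g_0+|g_0|^2\re u}{|1+ug_0|^2}\gtrsim\re g_0 .
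\]
This proves (a) and (b). For (c), write $g=\ell-\rho(w)+e$, where
\[
e=\chi\,(F-\ell)+(1-\chi)(|z-w|^2-\ell)-ug_0g .
\]
The middle term is Lipschitz and vanishes near the diagonal. The others are sums of products of Lipschitz functions, two of which are $O(d^{1/2})$. So the increments of $e$ are $O(h^2+hd^{1/2})$. The increments of $\ell$ are read off from its definition.
\end{proof}

\begin{Proposition}\label{prop:rep}
There is a bounded measurable function $\Lambda$ on $\Db\times X$, Lipschitz in $z$ uniformly in $w$, such that
\begin{equation}\label{rep}
f(z)=\int_X\Lambda(z,w)\,g(z,w)^{-\nu}f(w)\,d\mu(w)\qquad(z\in D).
\end{equation}
Here $f\in\HH$ in case (B), and $f$ is holomorphic in $D$ and continuous on $\Db$ in case (S).
\end{Proposition}
\begin{proof}
We use the Cauchy--Fantappi\`e formula \cite[\S1.10]{HL}. Let $\Omega$ be a bounded open set with $C^1$ boundary, let $z\in\Omega$, and let $Q$ be a $C^1$ map with $\langle Q(w),w-z\rangle\neq0$ on $b\Omega$. Then, for $f$ holomorphic in $\Omega$ and continuous on $\overline\Omega$,
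\[
f(z)=c_n\int_{b\Omega}\frac{f\;\Theta(Q)}{\langle Q,w-z\rangle^n},\qquad
\Theta(Q)=\sum_j(-1)^{j-1}Q_j\bigwedge_{k\ne j}dQ_k\wedge dw_1\wedge\dots\wedge dw_n .
\]
Only tangential derivatives of $Q$ occur. By approximation, uniformly and in $W^{1,n}(bD)$, the formula holds on $D$ for our Lipschitz map $Q(z,\cdot)$. This gives \eqref{rep} in case (S), with $g_0$ in place of $g$.

In case (B) we apply the formula on $D_t=\{\rho<-t\}$. On its boundary $\langle Q,w-z\rangle=g_0-t$. For fixed $z$ and small $t$, the function $g_0(z,\cdot)-t$ is bounded away from zero on $\Db$. Stokes' theorem, applied first to mollifications of $Q$, gives
\[
f(z)=c_n\int_{D_t}f\,\frac{(g_0-t)\,d\Theta(Q)-n\,dg_0\wedge\Theta(Q)}{(g_0-t)^{n+1}},
\]
and we let $t\to0$ by dominated convergence.

Both $Q$ and $g_0$ are finite sums of products of a Lipschitz function of $w$ and a smooth function of $(z,w)$. So in both cases the numerator is bounded and uniformly Lipschitz in $z$, for $w$ outside a fixed null set, on which we set it equal to $0$. Multiplying it by $(1+ug_0)^{-\nu}$ gives $\Lambda$.
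\end{proof}

We now introduce the flow. Let $\chi_0$ be a real smooth cut-off, equal to $1$ near $bD$ and compactly supported in $\{\partial\rho\ne0\}$. The vector field
\[
Y=i\chi_0\,\overline{\partial\rho}/|\partial\rho|^2
\]
is Lipschitz, and $\langle\partial\rho,Y\rangle=i\chi_0$. Its flow $\Phi_s$ therefore preserves $\rho$, and hence $X$. We have $\ell(\Phi_sz,z)=-is\chi_0(z)+O(s^2)$ and $|1-\chi_0|\lesssim|\rho|$ on $\Db$. So Proposition \ref{prop:g}(c) yields
\begin{equation}\label{flow}
|g(\Phi_sz,w)-g(z,w)+is|+|g(z,\Phi_{-s}w)-g(z,w)+is|\lesssim s^2+|s|\,d(z,w)^{1/2}.
\end{equation}
By Gronwall's inequality $\Phi_s$ is bi-Lipschitz with constant $e^{C|s|}$. Its Jacobian $J_s$ with respect to $\mu$ thus satisfies
\begin{equation}\label{jac}
e^{-C|s|}\le J_s\le e^{C|s|}.
\end{equation}
The operators $U_sf=J_s^{1/2}f\circ\Phi_s$ form a strongly continuous unitary group on $L^2(\mu)$. We write $U_s=e^{isZ}$ with $Z$ self-adjoint, so that
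\begin{equation}\label{calc}
\psi(rZ)=\frac1{2\pi}\int_{\mathbb R}\widehat\psi(s)\,U_{rs}\,ds\qquad(\psi\in C_c^\infty(\mathbb R)).
\end{equation}

\section{Molecules with weak cancellation}

\subsection{An algebra of singular integrals}

\begin{Definition}\label{def:mol}
Let $0<\alpha,r\le1$ and $w\in X$. A function $m$ on $X$ is an $\alpha$-molecule with centre $w$ and radius $r$ if, for all $z,z'\in X$,
\begin{enumerate}[\upshape(a)]
\item $|m(z)|\le G_r^\alpha(z,w)$;
\item $|m(z)-m(z')|\le(\delta(z,z')/r)^\alpha r^{-\nu}$;
\item $\big|\int_Xm\,d\mu\big|\le r^\alpha$.
\end{enumerate}
A sequence of kernels $(K_j)_{j\ge0}$ is left molecular if, for some $\alpha$ and $C$, each $C^{-1}K_j(\cdot,w)$ is an $\alpha$-molecule with centre $w$ and radius $r_j$. It is molecular if $(K_j)$ and $(K_j^*)$ are both left molecular.
\end{Definition}

Condition (c) is the weak cancellation condition of \cite{BLL}, with critical radius equal to $1$. Decreasing $\alpha$ costs at most a factor $2$. As in \cite{BLL}, weak cancellation suffices for almost orthogonality.

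\begin{Lemma}\label{lem:orth}
Let $m,m'$ be $\alpha$-molecules with centres $z,w$ and radii $r\le t$. Then, for some $\beta=\beta(\alpha)>0$,
\[
\Big|\int mm'\,d\mu\Big|\lesssim(r/t)^\beta G_t^\beta(z,w).
\]
\end{Lemma}
\begin{proof}
By \eqref{conv} the integral is $\lesssim G_t^\alpha(z,w)$. By (a) and (b), $|m'(v)-m'(z)|\lesssim(d(v,z)/t)^{\alpha/2}t^{-\nu}$. Hence the integral is also at most
\[
\int|m(v)||m'(v)-m'(z)|\,d\mu(v)+|m'(z)|\Big|\int m\,d\mu\Big|\lesssim\big((r/t)^{\alpha/2}+r^\alpha\big)t^{-\nu}.
\]
Since $r\le r/t$, the lemma follows from \eqref{mean}.
\end{proof}

\begin{Proposition}\label{prop:alg}
Let $(K_j)$ be molecular.
\begin{enumerate}[\upshape(i)]
\item The series $\sum_jK_j$ converges strongly on $L^2(\mu)$. Its sum has the kernel $\sum_jK_j(z,w)$, which satisfies \eqref{size} and \eqref{holder}.
\item If $(K'_k)$ is left molecular, or molecular, then so is $\big(\sum_kK_jK'_k\big)_j$.
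\end{enumerate}
Hence the sums of molecular sequences form an algebra $\MM$ which is closed under adjoints.
\end{Proposition}
\begin{proof}
(i) Lemma \ref{lem:orth} gives $\|K_jK_k^*\|+\|K_j^*K_k\|\lesssim2^{-\beta|j-k|}$, so the Cotlar--Stein lemma applies. We have $\sum_jG_{r_j}^\alpha\lesssim d^{-\nu}$, which identifies the kernel and gives \eqref{size}. If $\delta(z,z')\le c\,d(z,w)$ with $c$ small, then $d(z',w)\sim d(z,w)$. By \eqref{mean}, for some $0<\beta<\alpha/2$,
\[
|K_j(z,w)-K_j(z',w)|\lesssim(\delta(z,z')/r_j)^\beta\,G_{r_j}^{\alpha/2}(z,w).
\]
Summing in $j$, and doing the same for $K_j^*$, gives \eqref{holder}.

(ii) For $t\ge r$ we have $G_t^\beta\le(t/r)^{\beta/2}G_r^{\beta/2}$. So Lemma \ref{lem:orth} gives
\begin{equation}\label{prod}
|K_jK'_k(z,w)|\lesssim2^{-\beta|j-k|/2}G_{r_j}^{\beta/2}(z,w),
\end{equation}
and summing in $k$ proves (a). Since $\|K'_k(\cdot,w)\|_1\lesssim1$, the kernel $K_jK'_k$ inherits from $K_j$ the bounds (b) and (c) in the variable $z$, at radius $r_j$. If $(K'_k)$ is molecular, it inherits in the same way (b) and (c) in $w$ at radius $r_k$. These imply (b) and (c) at radius $r_j$ with a loss of $2^{(\nu+1)|j-k|}$.

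On the other hand, \eqref{prod} bounds the same increments by $2^{-\beta|j-k|/2}r_j^{-\nu}$ and the same integrals by $2^{-\beta|j-k|/2}$. Take a geometric mean with small weight on the inherited bounds. The result is summable in $k$, and gives (b) and (c) with a smaller $\alpha$.
\end{proof}

The next two lemmas turn smallness in $L^2$ into pointwise information. If $(K_j)$ is left molecular, then the inequality $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|_\infty$ gives
\begin{equation}\label{rows}
\|K_j(z,\cdot)\|_2\lesssim r_j^{-\nu/2},\qquad\|K_j(z,\cdot)-K_j(z',\cdot)\|_2\lesssim(\delta(z,z')/r_j)^{\alpha/2}r_j^{-\nu/2}.
\end{equation}

\begin{Lemma}\label{lem:sup}
Let $(K_j)$ be left molecular. There is $\beta>0$ with the following property. If $\|A\|\le1$ and $\|K_jA\|\lesssim\eta\le1$, then
\[
|K_jAf(z)|\lesssim\eta^\beta r_j^{-\nu/2}\|f\|_2\qquad(z\in X).
\]
\end{Lemma}
\begin{proof}
Compare $K_jAf(z)$ with its mean over $\{z':\delta(z,z')<sr_j\}$, where $0<s\le1$. By \eqref{rows} and Lemma \ref{lem:geom},
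\[
|K_jAf(z)|\lesssim(s^{\alpha/2}+\eta s^{-\nu/2})\,r_j^{-\nu/2}\|f\|_2 .
\]
Now take $s=\eta^{1/\nu}$.
\end{proof}

\begin{Lemma}\label{lem:smooth}
Let $(E_j)$ be left molecular with $\|E_j\|\lesssim r_j^\ep$, and let $E=\sum_jE_j$. Then there are $M\in\mathbb N$ and $\beta>0$ such that
\[
|E^Mf(z)|\lesssim\|f\|_2,\qquad|E^Mf(z)-E^Mf(z')|\lesssim\delta(z,z')^\beta\|f\|_2 .
\]
\end{Lemma}
\begin{proof}
Write $r=r_j$. Lemma \ref{lem:sup} gives $\|E_j(z,\cdot)\|_2\lesssim r^{\ep_1-\nu/2}$ for some $\ep_1>0$. Splitting at $d(z,w)=Lr$ we get $\|E_j(z,\cdot)\|_1\lesssim L^{\nu/2}r^{\ep_1}+L^{-\alpha}$, and we take $L=r^{-\ep_1/\nu}$. Thus, for some $\ep_2>0$,
\[
\|E_j\|_{L^p\to L^q}\lesssim r^{\ep_2-\nu(1/p-1/q)}
\]
when $(p,q)$ is $(2,2)$, $(2,\infty)$ or $(\infty,\infty)$. By interpolation this holds for $2\le p\le q\le\infty$. So $E$ maps $L^p$ to $L^q$ if in addition $1/p-1/q<\ep_2/\nu$, and some power of $E$ maps $L^2$ to $L^\infty$. For bounded $f$, \eqref{rows} gives
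\[
|E_jf(z)-E_jf(z')|\lesssim\min\big\{r^{\ep_2},\ \delta(z,z')^{\alpha/2}r^{-(\alpha+\nu)/2}\big\}\|f\|_\infty .
\]
The sum over $j$ is $\lesssim\delta(z,z')^\beta\|f\|_\infty$, so one more factor $E$ finishes the proof.
\end{proof}

\subsection{Holomorphic molecules}

For $\varphi\in C_c^\infty(0,\infty)$ and $0<r\le1$ define
\[
T_r[\varphi](z,w)=\frac1{\Gamma(\nu)}\int_0^\infty\tau^{\nu-1}\varphi(r\tau)\,e^{-\tau g(z,w)}\,d\tau .
\]
This kernel is continuous on $\Db\times\Db$ and holomorphic in $z$. Hence $T_r[\varphi]$ maps $L^2(\mu)$ into $\HH$.

\begin{Lemma}\label{lem:hol}
Let $\varphi\in C_c^\infty(0,\infty)$ and $\psi\in C_c^\infty(\mathbb R)$.
\begin{enumerate}[\upshape(i)]
\item We have $|T_r[\varphi]|\lesssim G_r^N$ for every $N$, and $(T_{r_j}[\varphi])_j$ is molecular with $\alpha=1/2$.
\item Both $\psi(rZ)\,T_r[\varphi]$ and $T_r[\varphi]\,\psi(rZ)$ equal $T_r[\psi\varphi]+O(r^{1/2})$.
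\end{enumerate}
\end{Lemma}
\begin{proof}
Write $T_r[\varphi]=r^{-\nu}\Psi(g/r)$. Integration by parts shows that $\Psi$ and $\Psi'$ decrease rapidly in the half-plane $\re\zeta\ge0$. Since $\re g\ge0$ and $|g|\sim d$, the size bound follows. If $\delta(z,z')\le r$, Proposition \ref{prop:g}(c) shows that replacing $z$ by $z'$ changes $g/r$ by at most $C(\delta(z,z')/r)^{1/2}(1+d/r)^{1/2}$. The mean value theorem then gives condition (b). For $\delta(z,z')>r$ it follows from the size bound. The variable $w$ is treated in the same way.

Put $\varphi_s(\tau)=e^{is\tau}\varphi(\tau)$, so that $T_r[\varphi_s]=r^{-\nu}\Psi(g/r-is)$ and $|T_r[\varphi_s]|\lesssim(1+|s|)^CG_r^1$. The points $g(\Phi_{rs}z,w)/r$ and $g(z,w)/r-is$ both lie in $\re\zeta\ge0$, within distance $C|s|$ of $g(z,w)/r$. By \eqref{flow} they differ by at most $Cr^{1/2}(1+|s|)^2(1+d/r)^{1/2}$. The same holds with $g(z,\Phi_{-rs}w)/r$. The mean value theorem therefore gives
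\begin{equation}\label{shift}
\begin{split}
|T_r[\varphi](\Phi_{rs}z,w)-T_r[\varphi_s](z,w)|&+|T_r[\varphi](z,\Phi_{-rs}w)-T_r[\varphi_s](z,w)|\\
&\lesssim r^{1/2}(1+|s|)^C\,G_r^1(z,w).
\end{split}
\end{equation}

To prove the weak cancellation, fix $s\in(0,1)$ with $e^{is\tau}\ne1$ on $\supp\varphi$, and let $\phi=\varphi/(e^{is\tau}-1)$. Then $\varphi=\phi_s-\phi$, and by \eqref{shift},
\[
T_r[\varphi](z,w)=T_r[\phi](\Phi_{rs}z,w)-T_r[\phi](z,w)+O\big(r^{1/2}G_r^1(z,w)\big).
\]
By \eqref{jac} the difference on the right has integral $O(r)$ in $z$. This proves (c) in $z$, and the proof in $w$ is identical.

For (ii), note that $U_{rs}T_r[\varphi]$ and $T_r[\varphi]U_{rs}$ have the kernels
\[
J_{rs}(z)^{1/2}\,T_r[\varphi](\Phi_{rs}z,w)\quad\text{and}\quad J_{-rs}(w)^{1/2}\,T_r[\varphi](z,\Phi_{-rs}w).
\]
If $r|s|\le1$, then \eqref{jac} and \eqref{shift} show that both operators equal $T_r[\varphi_s]+O(r^{1/2}(1+|s|)^C)$. If $r|s|>1$ this is trivial, after increasing $C$. Now integrate against $\widehat\psi$ and use \eqref{calc}.
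\end{proof}

Fix real $\varphi,\theta\in C_c^\infty(0,\infty)$ with
\[
\supp\varphi\subset[\tfrac12,2],\quad\sum_{k\in\mathbb Z}\varphi(2^{-k}\tau)=1,\quad\supp\theta\subset(\tfrac14,4),\quad\theta=1\text{ on }[\tfrac12,2].
\]
Put $T_0=0$ and, for $j\ge1$,
\[
T_j=T_{r_j}[\varphi],\qquad W_j=T_{r_j}[\theta],\qquad\Delta_j=\varphi(r_jZ).
\]
Then $T=\sum_jT_j$ belongs to $\MM$ and maps $L^2(\mu)$ into $\HH$.

Where $\re g>0$ we have $g^{-\nu}=\Psi_0(g)+\sum_{j\ge1}T_j$, with $\Psi_0$ entire. The kernel in \eqref{rep} is thus the sum of
\[
\Cau_0=\Lambda\,\Psi_0(g),\qquad\Cau_j(z,w)=\Lambda(z,w)\,T_j(z,w)\quad(j\ge1).
\]
Let $\lambda$ be multiplication by the bounded function $\Lambda(w,w)$, and put $R_j=\Cau_j-T_j\lambda$. Since $\Lambda$ is Lipschitz in $z$ and $|z-w|\le\delta(z,w)^{1/2}$, the kernel $R_j$ satisfies (b) and $|R_j|\lesssim r_j^{1/2}G_{r_j}^1$. Hence $(R_j)$ and $(\Cau_j)$ are left molecular, and $\|R_j\|\lesssim r_j^{1/2}$. Each $R_j$ has a bounded kernel, so $R=\sum_jR_j$ is compact. We set
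\[
\Cau=\sum_j\Cau_j=T\lambda+R .
\]

\begin{Proposition}\label{prop:closed}
We have $\Cau f=f$ for all $f\in\HH$, and $T$ has closed range.
\end{Proposition}
\begin{proof}
In case (B) the first claim is \eqref{rep}. In case (S) it suffices to take $f$ holomorphic in $D$ and continuous on $\Db$, and we must pass to the boundary. For $z\in bD$ and small $t>0$ let $z_t=z-t\,\overline{\partial\rho(z)}\in D$. Then $d(z_t,w)\gtrsim t+d(z,w)$ and
\[
\ell((\Phi_sz)_t,z_t)=-is+O(s^2+|s|t).
\]
By Proposition \ref{prop:g}(c), the estimate in $z$ in \eqref{flow} holds for the function $(z,w)\mapsto g(z_t,w)$, with $d(z_t,w)$ on the right. The proof of Lemma \ref{lem:hol}(i) therefore gives, uniformly in $t$,
\[
|T_j(z_t,w)|\lesssim G_{r_j}^1(z,w),\qquad\Big|\int T_j(z_t,w)\,d\mu(z)\Big|\lesssim r_j^{1/2}.
\]
Let $b$ be Lipschitz on $bD$. Subtracting from $\Lambda(z_t,w)b(z)$ its value at $z=w$, we find $|\int\Cau_j(z_t,w)b(z)\,d\mu(z)|\le C_br_j^{1/2}$. By \eqref{rep},
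\[
\int f(z_t)b(z)\,d\mu(z)=\sum_j\iint\Cau_j(z_t,w)f(w)b(z)\,d\mu(z)\,d\mu(w).
\]
We may let $t\to0$ term by term. This gives $\int fb\,d\mu=\int(\Cau f)b\,d\mu$, so $\Cau f=f$.

Thus $(I-R)f=T\lambda f\in\HH$ for $f\in\HH$. In particular $R$ restricts to a compact operator on $\HH$, so $(I-R)\HH$ is closed and of finite codimension in $\HH$. The range of $T$ lies between $(I-R)\HH$ and $\HH$, and is therefore closed.
\end{proof}

\section{Proof of the Calder\'on--Zygmund estimates}

We first show that the operators $\Delta_j$ separate the scales of $T$.

\begin{Lemma}\label{lem:sep}
There is $\ep>0$ such that each of $\Delta_jT$, $T\Delta_j$, $\Delta_jW_j$ and $W_j\Delta_j$ equals $T_j+O(r_j^\ep)$, and $\Delta_jR=O(r_j^\ep)$.
\end{Lemma}
\begin{proof}
The claims about $W_j$ are contained in Lemma \ref{lem:hol}(ii). For the others we may assume $j\ge3$.

Let $(K_k)$ be left molecular. Since $\delta(\Phi_sz,z)\lesssim|s|$, conditions (a) and (b), together with \eqref{mean} and \eqref{jac}, give $\|(U_s-I)K_k\|\lesssim(|s|/r_k)^\beta$ for $|s|\le r_k$. For larger $|s|$ this is trivial. As $\int\widehat\varphi=2\pi\varphi(0)=0$, formula \eqref{calc} yields
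\begin{equation}\label{lowhigh}
\|\Delta_jK_k\|\lesssim(r_j/r_k)^\beta .
\end{equation}
Consequently
\[
\|\Delta_jR\|\lesssim\sum_k\min\{r_k^{1/2},(r_j/r_k)^\beta\}\lesssim r_j^\ep .
\]

If $|k-j|\ge3$ then $\Delta_j\theta(r_kZ)=0$, while $T_k=\theta(r_kZ)T_k+O(r_k^{1/2})$ by Lemma \ref{lem:hol}(ii). So $\|\Delta_jT_k\|\lesssim r_k^{1/2}$. With \eqref{lowhigh}, these terms contribute $O(r_j^\ep)$ to $\Delta_jT$. If $|k-j|\le2$, Lemma \ref{lem:hol}(ii) gives
\[
\Delta_jT_k=T_{r_j}[\varphi\,\varphi(2^{j-k}\cdot)]+O(r_j^{1/2}),
\]
and the main terms add up to $T_j$. The proof for $T\Delta_j$ is the same, with \eqref{lowhigh} applied to $(T_k^*)$.
\end{proof}

Choose $c_1>0$ so small that the self-adjoint operators
\[
A=I-c_1T^*T,\qquad A_j=I-c_1W_j^*W_j
\]
all lie between $0$ and $I$. Since $T$ has closed range, the non-zero spectrum of $T^*T$ is bounded away from $0$. By the spectral theorem,
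\begin{equation}\label{gap}
\|TA^m\|\lesssim e^{-\gamma m}\qquad(m\ge0).
\end{equation}
By Lemma \ref{lem:sep}, consecutive operators in the list
\[
\Delta_jW_j^*W_j,\quad T_j^*W_j,\quad T^*\Delta_jW_j,\quad T^*T_j,\quad T^*T\Delta_j
\]
differ by $O(r_j^\ep)$. Thus $\Delta_jA_j=A\Delta_j+O(r_j^\ep)$. Since $A$ and $A_j$ are contractions and $T_j=T\Delta_j+O(r_j^\ep)$, we obtain
\begin{equation}\label{inter}
T_jA_j^m=TA^m\Delta_j+O\big((m+1)r_j^\ep\big).
\end{equation}
For $m\le j$ we have $r_j\le2^{-m}$. So, with a smaller $\gamma$,
\begin{equation}\label{localgap}
\|T_jA_j^m\|\lesssim e^{-\gamma m}\qquad(0\le m\le j).
\end{equation}

Our approximation to $\Pi$ at scale $r_j$ is the truncated Neumann series
\[
P_j=c_1\sum_{m=0}^{j-1}T_jA_j^mW_j^*,\qquad P_0=0 .
\]

\begin{Proposition}\label{prop:P}
The sequence $(P_j)$ is molecular, and $\|T_j-P_jT\|+\|P_jR\|\lesssim r_j^\ep$ for some $\ep>0$.
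\end{Proposition}
\begin{proof}
Fix $j\ge1$ and write $r=r_j$. Put $a_z=\overline{T_j(z,\cdot)}$ and $b_w=\overline{W_j(w,\cdot)}$. The kernel of $T_jA_j^mW_j^*$ is
\[
p_m(z,w)=(A_j^mb_w,a_z)_{L^2}=(b_w,A_j^ma_z)_{L^2}.
\]

\emph{Step 1: decay in the mean.} We claim that for all $N,S\ge1$,
\begin{equation}\label{annuli}
\|A_j^mb_w\|_{L^2(\{d(\cdot,w)>Sr\})}\le C_N(m+1)^{C_N}S^{-N}r^{-\nu/2},
\end{equation}
and likewise for $a_z$. By Lemma \ref{lem:hol}(i) and \eqref{conv}, the kernel of $W_j^*W_j$ is $\lesssim G_r^N$. For $L\ge1$, let $\widetilde A$ be obtained from $A_j$ by cutting this kernel off to $\{d\le Lr\}$. Let $\widetilde b$ be $b_w$ cut off to $\{d(\cdot,w)\le Lr\}$. Then
\[
\|A_j-\widetilde A\|\lesssim L^{-N},\qquad\|b_w-\widetilde b\|_2\lesssim L^{-N}r^{-\nu/2}.
\]
By Lemma \ref{lem:geom}(i), $\widetilde A^m\widetilde b$ vanishes where $d(\cdot,w)>C_0(m+1)^\kappa Lr$. Take $L=S/(C_0(m+1)^\kappa)$. If $L\ge m+1$, then
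\[
\|A_j^m-\widetilde A^m\|\le(1+CL^{-N})^m-1\lesssim mL^{-N},
\]
and \eqref{annuli} follows. If $L<m+1$, then $S\lesssim(m+1)^{\kappa+1}$, and \eqref{annuli} follows from $\|A_j\|\le1$.

\emph{Step 2: size and regularity.} Every point $v$ has $d(v,w)\gtrsim d(z,w)$ or $d(v,z)\gtrsim d(z,w)$. Applying the Cauchy--Schwarz inequality and \eqref{annuli} on these two sets gives
\[
|p_m(z,w)|\lesssim(m+1)^C\,G_r^1(z,w).
\]
By \eqref{rows} and $\|A_j\|\le1$, the kernel $p_m$ satisfies (b) in each variable with $\alpha=1/4$, uniformly in $m$. On the other hand, Lemma \ref{lem:sup} and \eqref{localgap} give
\[
|p_m(z,w)|=|T_jA_j^mb_w(z)|\lesssim e^{-\gamma m}r^{-\nu}\qquad(m<j).
\]
We take geometric means of this bound with the previous two, and sum in $m$. This proves (a) and (b) for $P_j$ and $P_j^*$.

\emph{Step 3: weak cancellation.} Summing \eqref{annuli} over dyadic annuli gives $\|A_j^mb_w\|_1+\|A_j^ma_z\|_1\lesssim(m+1)^C$. By the weak cancellation of $T_j$,
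\[
\Big|\int p_m(z,w)\,d\mu(z)\Big|\le\sup_v\Big|\int T_j(z,v)\,d\mu(z)\Big|\,\|A_j^mb_w\|_1\lesssim(m+1)^Cr^{1/2}.
\]
The integral in $w$ is estimated in the same way, using $W_j$ and $A_j^ma_z$. The sum over $m<j$ is $\lesssim r^{1/4}$. Hence $(P_j)$ is molecular.

\emph{Step 4: the norm estimates.} By \eqref{gap}, the operators $V_j=c_1\sum_{m<j}TA^mT^*$ are uniformly bounded. Telescoping gives $V_jT=T-TA^j$. Lemma \ref{lem:sep} gives $\Delta_jW_j^*=T^*\Delta_j+O(r^\ep)$, so by \eqref{inter},
\[
P_j=V_j\Delta_j+O(j^2r^\ep).
\]
Using Lemma \ref{lem:sep} again, we get $P_jR=O(j^2r^\ep)$ and
\[
P_jT=V_jT\Delta_j+O(j^2r^\ep)=T_j+O(e^{-\gamma j}+j^2r^\ep).
\]
Decreasing $\ep$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Let $P=\sum_jP_j\in\MM$. Since $T_j$ and $W_j$ map into $\HH$, we have
\begin{equation}\label{PPi}
\Pi P=P=P\Pi .
\end{equation}
Consider
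\[
E_j=\Cau_j-P_j\Cau=(T_j-P_jT)\lambda+R_j-P_jR .
\]
The first expression and Proposition \ref{prop:alg}(ii) show that $(E_j)$ is left molecular. The second and Proposition \ref{prop:P} show that $\|E_j\|\lesssim r_j^\ep$. So Lemma \ref{lem:smooth} applies to $E=\sum_jE_j=\Cau-P\Cau$. For some $M$ we therefore have $E^Mf(z)=(f,e_z)_{L^2}$, where
\[
\|e_z\|_2\lesssim1,\qquad\|e_z-e_{z'}\|_2\lesssim\delta(z,z')^\beta .
\]

Proposition \ref{prop:closed} says that $\Cau\Pi=\Pi$. With \eqref{PPi} this gives $E\Pi=\Pi-P$, an operator with range in $\HH$. Hence
\[
E^M\Pi=(\Pi-P)^M=\Pi-P',
\]
where $P'$ is a polynomial in $P$ without constant term. Thus $P'\in\MM$ and $\Pi P'=P'=P'\Pi$. Multiplying the last display on the right by its adjoint, we arrive at
\begin{equation}\label{final}
\Pi=\big(P'+P'^*-P'P'^*\big)+E^M\Pi(E^M)^* .
\end{equation}
The first term lies in $\MM$, so its kernel satisfies \eqref{size} and \eqref{holder}. The second has the kernel $(\Pi e_w,e_z)_{L^2}$, which is bounded and H\"older continuous in each variable. Since $d$ is bounded, it too satisfies \eqref{size} and \eqref{holder}.

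In case (B) the resulting kernel is continuous on $D\times D$. Its defining series converges uniformly in $w$ for each $z$, so it represents $\Pi$ on all of $L^2(D)$. It is therefore the Bergman kernel.
\end{proof}

\section{Proofs of applications}

\subsection{Lebesgue spaces and weights}

\begin{proof}[\bf Proof of Theorem \ref{thm:Lp}]
The $\delta$-ball about $z$ of radius $\delta(z,w)$ lies in $\{v:d(z,v)\lesssim d(z,w)\}$, so its measure is $\lesssim d(z,w)^\nu$. Since also $\delta\le d$, Theorem \ref{thm:main} shows that $K$ is a standard kernel on $(X,\delta,\mu)$. On a space of homogeneous type, an $L^2$-bounded operator with a standard kernel is of weak type $(1,1)$ and bounded on $L^p$ \cite{CW1}, and it satisfies the weighted bound in (b) \cite{AV}. This proves (a) and (b).

For (c), we first note that the commutator $[\Pi,\omega]$ is compact on $L^p$. By uniform approximation it suffices to take $\omega$ Lipschitz. If $(K_j)$ is molecular, then $[K_j,\omega]$ has a bounded kernel dominated by $r_j^{\alpha/2}G_{r_j}^{\alpha/2}$. So \eqref{final} expresses $[\Pi,\omega]$ as a norm convergent series of compact operators.

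It follows that $N_\omega=\Pi\omega\Pi+(I-\Pi)$ is inverted by $N_{1/\omega}$ modulo compact operators. The homotopy $1-t+t\omega$ shows that $N_\omega$ has index $0$ on $L^p$. It is positive definite on $L^2$, hence injective and invertible on $L^p$ for $p\ge2$. The orthogonality relation $\Pi\omega(f-\Pi_\omega f)=0$ gives $\Pi_\omega=N_\omega^{-1}\Pi\omega$. This proves (c) for $p\ge2$, and the case $p<2$ follows by duality with respect to $\omega\,d\mu$.
\end{proof}

\subsection{The $T1$ criterion on BMO}

\begin{proof}[\bf Proof of Theorem \ref{thm:T1}]
We use the splitting from \cite{BLL}. Let $r_B\le1$, and let $B^*$ be a fixed large dilate of $B$, so that \eqref{holder} applies for $z,z'\in B$ and $w\notin B^*$. Write
\[
f=(f-f_B)\mathbf 1_{B^*}+(f-f_B)\mathbf 1_{bD\setminus B^*}+f_B=:f_1+f_2+f_B .
\]
The $L^2$ bound gives $\osc_B\Sz(bf_1)\lesssim\|b\|_\infty\|f\|_{BMO}$. By \eqref{holder},
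\[
\osc_B\Sz(bf_2)\lesssim\|b\|_\infty\sum_{k\ge1}\frac{2^{-k\beta}}{\mu(2^kB^*)}\int_{2^kB^*}|f-f_B|\,d\mu\lesssim\|b\|_\infty\|f\|_{BMO}.
\]
Therefore
\[
\big|\osc_B\Sz(bf)-|f_B|\osc_B(\Sz b)\big|\lesssim\|b\|_\infty\|f\|_{BMO}.
\]
Sufficiency follows from $|f_B|\lesssim\log(2/r_B)\|f\|_{BMO}$, larger balls being controlled by the $L^2$ norm. For necessity take $f=\log^+(2/\delta(\cdot,z_B))$, where $z_B$ is the centre of $B$. Then $\|f\|_{BMO}\lesssim1$ and $f_B\ge\log(2/r_B)$.

Since $\Sz1=1$, the choice $b=1$ shows that $\Sz$ is bounded on BMO. The dual of $H^1$ is BMO, and $L^2$ is a dense subspace of $H^1$ \cite{CW2}. As $\Sz$ is self-adjoint, it is bounded on $H^1$.
\end{proof}

\subsection{The Bergman kernel and the Bloch space}

\begin{proof}[\bf Proof of Theorem \ref{thm:Bloch}]
We have $\delta(z,z')\lesssim|z-z'|$, and $d$ vanishes only on the boundary diagonal. So the first claim follows from \eqref{holder}.

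For the second, fix $z\in D$ and let $t=|\rho(z)|\le d(z,w)$. We apply Cauchy's estimate to $K(\cdot,w)-K(z,w)$ on a Euclidean ball of radius $ct$ about $z$. By \eqref{holder},
\[
|\nabla_zK(z,w)|\lesssim t^{\beta-1}d(z,w)^{-\nu-\beta}\lesssim t^{-1}G_t^\beta(z,w).
\]
Integrating in $w$ gives $|\nabla\Be f(z)|\lesssim t^{-1}\|f\|_\infty$, and $t\sim\dist(z,bD)$.
\end{proof}

\end{document}
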